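\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{quest}[subsection]{Question}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\heading}[1]{\medskip\noindent{\textbf{\sffamily #1}}}

\title{Boundedness of singular fibres of Calabi--Yau fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

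\begin{document}

\begin{abstract}
We prove a finiteness theorem of Kodaira--N\'eron type for degenerations of
polarised Calabi--Yau varieties of any dimension. Every such degeneration has,
without base change, a minimal model with canonical singularities whose
scheme-theoretic fibres lie in a bounded family depending only on the dimension
and the degree of the polarisation. These models generalise the minimal
Weierstrass models of elliptic curves. They also exist over Dedekind schemes of
mixed or positive characteristic once a fixed integer is inverted. We prove an
analogous result for fibrations in good minimal models over bases of any
dimension. The main point is that all these models are pullbacks of finitely
many universal minimal models, which we construct using toroidal geometry.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
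\section{\bf Introduction}

Unless another base is specified, varieties are defined over an algebraically
closed field $\Bbbk$ of characteristic zero.

\heading{Singular fibres of Calabi--Yau fibrations.}
Kodaira's list of singular fibres of minimal elliptic surfaces is infinite, even
when there is a section, because of the series $I_n$ and $I_n^*$. The list
becomes finite once the total space is allowed to have canonical singularities.

\begin{thm}[\cite{Kod,Ner}]\label{t-kodaira}
An elliptic surface with a section over a smooth curve $Z$ is birational over
$Z$ to a fibration $X\to Z$ such that $X$ has canonical singularities,
$K_X\sim 0/Z$, and every fibre is a plane cubic.
\end{thm}

Artin and Winters \cite{AW} proved a related finiteness theorem for curves of
fixed genus. For Calabi--Yau fibres of higher dimension, classifications exist
for special classes. Matsushita \cite{Mat} and Hwang--Oguiso \cite{HO} treat
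general singular fibres of Lagrangian fibrations. Kim \cite{Kim} asks whether
singular fibres of minimal abelian fibrations can be classified, and does this
for $\delta$-regular fibrations. Alexeev \cite{Ale} extends Kodaira's
classification, in the form with canonical total spaces, to a series of weighted
hypersurfaces. For arbitrary polarised Calabi--Yau fibres, Birkar
\cite[Theorem~1.9]{B-fib} bounds the multiplicities of the singular fibres.

An explicit list cannot be expected in general, since the smooth fibres are
themselves not classified. The part of the problem that makes sense in every
dimension is finiteness. Here a \emph{Calabi--Yau variety} over a field of
characteristic zero is a geometrically integral projective variety $G$ with
canonical singularities and $K_G\equiv 0$.

\begin{quest}\label{q-main}
Consider fibrations over smooth curves whose generic fibres are polarised
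Calabi--Yau varieties of fixed dimension and bounded degree. Do they have
minimal models with canonical singularities whose singular fibres form a bounded
family?
\end{quest}

Our first result gives a positive answer.

\begin{thm}\label{t-curves}
Let $d,v$ be positive integers. There exist positive integers $m,a$ and a
bounded family $\mc P$ of projective schemes, depending only on $d,v$, with the
following property. Let $Z$ be a smooth curve, $G$ a Calabi--Yau variety of
dimension $d$ over $\Bbbk(Z)$, and $H$ an ample Cartier divisor on $G$ with
$H^d\le v$. Then there is a flat projective morphism $X\to Z$ with generic fibre
$G$ such that
\begin{itemize}
\item[\emph{(1)}] $X$ has canonical singularities and $mK_X\sim 0/Z$,
\item[\emph{(2)}] $\mc O_G(aH)$ extends to an invertible sheaf on $X$ which is
very ample over $Z$, and
\item[\emph{(3)}] every scheme-theoretic closed fibre of $X\to Z$ belongs to
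$\mc P$.
\end{itemize}
\end{thm}

The theorem applies, for example, to K3 surfaces, hyperk\"ahler manifolds, and
torsors under abelian varieties. It involves no base change, and no condition on
the monodromy, the genus of $Z$, or the degree of the moduli map.

The fibres $I_n$ show that ``canonical'' cannot be replaced by ``terminal'' in
(1). The bound on $H^d$ is also necessary. Indeed, let $\mu_n$ act on an
elliptic curve $C$ by translations and on $\Aff^1$ by multiplication, faithfully
in both cases. Then $(C\times\Aff^1)/\mu_n\to\Aff^1/\mu_n$ is the only minimal
model of its generic fibre, and it has a fibre of multiplicity $n$.

\begin{cor}\label{c-types}
In Theorem~\ref{t-curves}, the number of irreducible components of a closed
fibre of $X\to Z$ is bounded in terms of $d,v$. If $\Bbbk=\C$, these fibres have
only finitely many homeomorphism types for given $d,v$. Moreover, if $Y\to Z$ is
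any terminal minimal model birational to $X$ over $Z$, then $Y\dashrightarrow X$
is a crepant birational contraction.
\end{cor}

Thus, as in Kodaira's list, all but boundedly many components of a singular
fibre of $Y$ are crepant exceptional divisors over a relatively bounded model.

\heading{Arithmetic bases and bases of higher dimension.}
In mixed characteristic the existence of minimal models is already a problem;
see \cite{Kaw94,TY,BMP} for relative dimension two. Our proof runs the minimal
model program only on finitely many varieties over $\Q$. It therefore gives
existence together with boundedness in every dimension, away from a finite set
of primes which does not depend on the individual variety.

\begin{thm}\label{t-arith}
Let $d,v$ be positive integers. There exist positive integers $N,m,a$, depending
only on $d,v$, with the following property. Let $Z$ be an excellent integral
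Dedekind scheme over $\Z[1/N]$ with function field $K$. Let $G$ be a
geometrically integral projective $K$-variety of dimension $d$, with an ample
Cartier divisor $H$ such that $H^d\le v$. Assume that either
\begin{itemize}
\item[\emph{(i)}] $K$ has characteristic zero and $G$ is a Calabi--Yau variety, or
\item[\emph{(ii)}] $G$ is smooth, $H$ is very ample, and $\ell K_G\sim0$ for
some $1\le \ell\le v$.
\end{itemize}
Then $G$ is the generic fibre of a flat projective morphism $X\to Z$ such that
$X$ is normal and Cohen--Macaulay with canonical singularities,
$mK_{X/Z}\sim0/Z$, and $\mc O_G(aH)$ extends to an invertible sheaf which is
very ample over $Z$.
\end{thm}

In particular, a polarised Calabi--Yau variety over a number field $K$ has such
a model over $\mc O_K[1/N]$. The integer $N$ is independent of $K$ and of the
places of bad reduction.

Over a base of higher dimension we allow a birational modification of the base,
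as Miranda \cite{Mir} does for elliptic threefolds. The fibres need only have
semi-ample canonical divisor.

\begin{thm}\label{t-higher}
Let $d,e,v$ be positive integers. There exist a positive integer $m$ and a
bounded family $\mc P$ of projective schemes, depending only on $d,e,v$, with
the following property. Let $Z$ be a variety of dimension $e$. Let $G$ be a
geometrically integral projective variety of dimension $d$ over $\Bbbk(Z)$ with
canonical singularities and $K_G$ semi-ample. Assume that $G$ has a very ample
divisor $H$ with $H^d\le v$. Then there are a resolution $Z'\to Z$ and a
projective morphism $X\to Z'$ with generic fibre $G$ such that
\begin{itemize}
\item[\emph{(1)}] $X$ is a variety with canonical singularities,
\item[\emph{(2)}] $mK_X$ is Cartier and base point free over $Z'$, and
\item[\emph{(3)}] every scheme-theoretic closed fibre of $X\to Z'$ belongs to
$\mc P$.
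\end{itemize}
\end{thm}

We do not claim that $X\to Z'$ is flat. The constants in all three theorems come
from Noetherian induction and are not effective.

\heading{Other bounded models.}
After a finite base change, degenerations of polarised Calabi--Yau varieties
have bounded semi-log canonical limits \cite{KX,B-pol}. Birational boundedness
of the components of locally stable degenerations is proved in \cite{Jiao}. For
boundedness of total spaces under global numerical conditions, see
\cite{JJZ,Zhu}.

Relatively bounded toroidal models over curves are constructed by Birkar
\cite{B-tor} using alterations. Birkar and Qu \cite{BQ} construct such models
birationally, by toroidalising a universal family once and pulling the result
back to each curve. We use their device in \S\ref{ss-toroidal}. Toroidal models
are in general neither canonical nor minimal, and what has to be controlled is
the passage from them to minimal models.

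\heading{Universal minimal models and sketch of the proof.}
Let $\mc V\to\mc B$ be a toroidal compactification of a universal family of
generic fibres. A degeneration gives a curve germ $Z\to\mc B$, whose orders of
contact with the boundary form an arbitrarily large vector $\beta\in\N^q$. The
pullback of a minimal model of $\mc V$ over $\mc B$ usually does not have
canonical singularities. For Weierstrass equations, this is the loss of
minimality under ramified base change.

We write $\beta=b+\sum c_k\rho_k$, where $b$ lies in a finite set, the $\rho_k$
are fixed and sufficiently divisible, and $c_k\in\N$. We then factor $Z\to\mc B$
through one of finitely many smooth varieties $S$, which has one extra
coordinate for $b$ and one for each $\rho_k$. On $Z$ these coordinates become
$\pi$ and $\pi^{c_k}$, where $\pi$ is a uniformiser. Let $\mc X\to S$ be a good
minimal model of the induced family. The proof has two parts.
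\begin{itemize}
\item[(i)] Regular relative pluricanonical forms over $S$ restrict to regular
forms over $Z$ (Proposition~\ref{p-regular}). This reduces to a statement about
lattice points in polyhedra.
\item[(ii)] Whenever (i) holds, the scheme $\mc X\times_SZ$ is irreducible,
normal, and canonical (Proposition~\ref{p-restrict}). This uses only duality and
a connectedness theorem, so it holds in any characteristic.
\end{itemize}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Preliminaries}

We use the terminology of \cite{KM}, and put $\N=\Z_{\ge0}$. A set of projective
schemes over fields is \emph{bounded} if its members are base changes of one
projective morphism between schemes of finite type over $\Z$. We denote by $\PP$
a fixed projective space over $\Z$ with fixed homogeneous coordinates.

\subsection{Bases and models}

A \emph{base} is a separated, excellent, regular, integral scheme $Z$ of finite
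dimension. Let $K$ be its function field, and let $G\subset\PP_K$ be a
geometrically integral closed subvariety of dimension $d\ge1$. A \emph{model} of
$G$ over $Z$ is a normal integral separated $Z$-scheme $Y$ of finite type whose
function field is identified with $K(G)$ over $K$. A \emph{divisor of $G/Z$} is
a prime divisor $E$ on some model; we identify two of these if they define the
same valuation $\ord_E$. Each of them has a centre on every model that is proper
over $Z$.

On the regular locus of a model $Y$, the morphism to $Z$ is a local complete
intersection morphism. It therefore has an invertible relative canonical sheaf,
with generic stalk $\bigwedge^d\Omega_{K(G)/K}$. We denote the reflexive
extension of this sheaf by $\omega_{Y/Z}=\mc O_Y(K_{Y/Z})$. It is the cohomology
sheaf in degree $-d$ of the relative dualising complex.

\subsection{Forms}

An \emph{$(m,a)$-form} is a rational section of
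$(\bigwedge^d\Omega_{G/K})^{\otimes m}\otimes\mc O_G(a)$. Let $E$ be a prime
divisor on a model $Y$. The order along $E$ of an $(m,0)$-form is its order as a
rational section of $\mc O_Y(mK_{Y/Z})$. For an $(m,a)$-form $s$, choose a
homogeneous coordinate $w$ with $\ord_E(w'/w)\ge0$ for all coordinates $w'$, and
put $\ord_Es=\ord_E(s/w^a)$. These orders depend only on the valuation. We call
$s$ \emph{regular over $Z$} if $\ord_Es\ge0$ for every divisor $E$ of $G/Z$. The
zero form has order $+\infty$.

In characteristic zero, the next lemma is the familiar fact that logarithmic
forms have at most simple poles. We include a proof valid in any characteristic.

\begin{lem}\label{l-logforms}
Let $\pi_1,\dots,\pi_e$ be functions on a base $Z$ such that, at each point,
those which vanish form part of a regular system of parameters. Let $E$ be a
divisor of $G/Z$, and put $h_l=\ord_E\pi_l$. Let
$\eta=\dlog g_1\wedge\dots\wedge\dlog g_d$ with $g_i\in K(G)^*$. Then
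\[
\ord_E\eta\ge h_1+\dots+h_e-1 .
\]
If $\ord_Eg_i=0$ for all $i$, then also $\ord_E\eta\ge0$.
\end{lem}

\begin{proof}
Localise $Z$ at the image of the generic point $\xi$ of $E$, and discard the
$\pi_l$ with $h_l=0$. Let $t$ be a uniformiser at $\xi$. Write
$\pi_l=t^{h_l}u_l$ and $g_i=t^{n_i}v_i$, where $u_l,v_i$ are units at $\xi$.
Embed a neighbourhood $Y$ of $\xi$ in an affine space $W$ over $Z$, so that $t$,
the $u_l$ and the $v_i$ are restrictions of distinct coordinates. We denote
these coordinates by the same letters. Let $\mathfrak a\subset\mc O_{W,\xi}$ be
the ideal of $Y$.

The functions $f_l=\pi_l-t^{h_l}u_l$ lie in $\mathfrak a$. Since
$(t,f_1,\dots,f_e)=(t,\pi_1,\dots,\pi_e)$, they form part of a regular system of
parameters of $\mc O_{W,\xi}$. As $Y$ is regular at $\xi$, they extend to a
regular sequence $f_1,\dots,f_c$ generating $\mathfrak a$. By adjunction,
$\ord_E\eta$ is the order along $E$ of the rational section
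\[
\bigwedge_{i=1}^d\Big(n_i\frac{dt}{t}+\frac{dv_i}{v_i}\Big)
\wedge df_1\wedge\dots\wedge df_c
\]
of $\det\Omega_{W/Z}|_Y$. For $l\le e$ we have
$df_l=-t^{h_l}(h_lu_l\,dt/t+du_l)$. So this section is $t^{\sum h_l}$ times a
wedge product of one-forms with logarithmic poles along $t=0$. Such a product
has at most a simple pole, which gives the first claim. If all $n_i$ vanish,
every factor in the display is regular, which gives the second.
\end{proof}

\subsection{Good models}\label{ss-good}

Let $m,a$ be positive integers. A \emph{good model of type $(m,a)$} of $G$ over
$Z$ is a Cohen--Macaulay model $X$, projective over $Z$ with generic fibre $G$,
together with invertible subsheaves $\mc L$ and $\mc M$ of the constant sheaves
of $(m,0)$-forms and $(m,a)$-forms respectively, such that
\begin{itemize}
\item[(a)] $\mc L$ is globally generated over $Z$ and $\mc M$ is very ample over
$Z$, and
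\item[(b)] if $s$ generates $\mc L$ or $\mc M$ on an open set $V\subset X$, then
$\ord_Es\ge0$ for every divisor $E$ of $G/Z$ with centre in $V$, with equality
when $E$ is a prime divisor on $V$.
\end{itemize}
For $\mc L$, condition (b) says that $\mc L=\mc O_X(mK_{X/Z})$ and that $X$ has
canonical singularities. For $\mc M$, it implies
$\mc M|_G=\mc O_G(mK_G)\otimes\mc O_G(a)$.

\begin{lem}\label{l-unique}
A good model of a given type is unique if it exists. Hence good models of the
same type over the members of an open cover of $Z$ glue to a good model over
$Z$.
\end{lem}

\begin{proof}
We may assume that $Z$ is affine. By (b) and properness, every section of
$\mc M^{\otimes k}$ is a regular $(km,ka)$-form. By the equality in (b) and
normality, every regular $(km,ka)$-form is a section of $\mc M^{\otimes k}$. So
$X$ is the Proj of an algebra that depends only on $Z$, on $G\subset\PP_K$ and
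on $(m,a)$. The sheaves $\mc L$ and $\mc M$ are determined by (b).
\end{proof}

\begin{lem}\label{l-exist}
Let $S$ be a smooth affine variety over $\Q$, and $S^\circ\subset S$ a dense
open subset. Let $\mc G^\circ\subset\PP\times S^\circ$ be a closed subvariety
with geometrically integral generic fibre $G$. Assume that $\mc G^\circ$ has
canonical singularities and that $K_{\mc G^\circ}$ is semi-ample over $S^\circ$.
Then, for every sufficiently small rational $\epsilon>0$ and every sufficiently
divisible $m$, there is a good model of $G$ over $S$ of type $(m,\epsilon m)$
whose restriction to $S^\circ$ is $\mc G^\circ$.
\end{lem}

\begin{proof}
Let $W$ be a resolution of the closure of $\mc G^\circ$ in $\PP\times S$, and
let $\Theta$ be the pullback of a general hyperplane. Put
\[
\mc X=\Proj\bigoplus_k H^0\big(W,k(K_{W/S}+\epsilon\Theta)\big),
\]
where $k$ runs over the multiples of the denominator of $\epsilon$. As $W$ is
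smooth and maps to $\PP$, the $k$-th summand is the space of
$(k,\epsilon k)$-forms regular over $S$. Since $\mc G^\circ$ is canonical and
$K_{\mc G^\circ}+\epsilon\,\mc O(1)$ is relatively ample, $\mc X$ restricts to
$\mc G^\circ$ over $S^\circ$. The construction commutes with extension of the
ground field. So we may check the remaining properties over $\C$, on each
component of $S_\C$.

Over $S^\circ$, a minimal model of $W$ over $\mc G^\circ$ is a good minimal
model of $W$. By \cite[Theorem~1.1]{HX}, a klt pair with a good minimal model
over a dense open subset of the base has one over the whole base. So $W$ has a
good minimal model $W'$ over $S$, and $W'$ is $\Q$-factorial and terminal. Let
$W'\to Q$ be the contraction over $S$ defined by $K_{W'}$.

The transform $\Theta'$ of $\Theta$ is big over $Q$, and $(W',\epsilon\Theta')$
is klt for small $\epsilon$. By \cite[Theorem~1.2]{BCHM}, this pair has a log
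canonical model $(W'',\epsilon\Theta'')$ over $Q$. Since $K_{W'}\sim_\Q0/Q$, the
variety $W''$ is independent of $\epsilon$, and $W'\dashrightarrow W''$ is a
crepant birational contraction. Thus $W''$ is canonical, hence Cohen--Macaulay.
Moreover, $K_{W''}$ is the pullback of a $\Q$-divisor on $Q$ that is ample over
$S$, and $\Theta''$ is ample over $Q$. So $K_{W''}+\epsilon\Theta''$ is ample
over $S$ for small $\epsilon$.

Each prime divisor on $W$ contracted by $W\dashrightarrow W'$ has positive
discrepancy with respect to $W'$, hence also with respect to
$(W',\epsilon\Theta')$ for small $\epsilon$. Therefore sufficiently divisible
multiples of $K_W+\epsilon\Theta$, $K_{W'}+\epsilon\Theta'$ and
$K_{W''}+\epsilon\Theta''$ have the same direct images on $S$. It follows that
$\mc X=W''$. Take $\mc L=\mc O(mK_{\mc X/S})$ and
$\mc M=\mc O(mK_{\mc X/S}+\epsilon m\Theta'')$. Both are generated by regular
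forms. The equality in \S\ref{ss-good}(b) holds because every prime divisor on
$\mc X$ appears on $W$.
\end{proof}

\subsection{Admissible families}

An \emph{admissible family} is a closed subscheme $\mc G\subset\PP\times T$,
flat over a scheme $T$ of finite type over $\Z$, whose geometric fibres of
characteristic zero are $d$-dimensional varieties with canonical singularities
and semi-ample canonical divisor.

\begin{lem}\label{l-admissible}
Given $d,v$, there is an admissible family $\mc G\to T$ with the following
property. Let $G$ be a geometrically integral projective variety of dimension
$d$ over a field $K$, and $H$ a very ample divisor with $H^d\le v$. Assume that
either
\begin{itemize}
\item[\emph{(i)}] $K$ has characteristic zero, $G$ is canonical, and $K_G$ is
semi-ample, or
\item[\emph{(ii)}] $G$ is smooth and $\ell K_G\sim0$ for some $1\le\ell\le v$.
\end{itemize}
Then $(G,\mc O_G(H))$ is the fibre of $(\mc G,\mc O(1))$ over a $K$-point of
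$T$.
\end{lem}

\begin{proof}
The system $|H|$ embeds $G$ in $\PP=\PP^{v+d}$, and only finitely many Hilbert
polynomials occur \cite[XIII, Corollaire~6.11]{SGA6}. It is enough to show that
(i) defines a constructible subset of the corresponding Hilbert scheme over
$\Q$, and that (ii) does so over $\Z$. We can then take for $T$ a finite
disjoint union of locally closed subschemes of the Hilbert scheme over $\Z$.
Condition (ii) is constructible by generic base change.

Condition (i) spreads out from a point to an open subset of its closure. It
therefore suffices to show that if (i) holds at a dense set of closed points of
a variety $V$ in the Hilbert scheme, then it holds at the generic point. We may
work over $\C$ and assume that $V$ is smooth and the fibres are normal and
integral. A variety is canonical near any Cartier divisor with canonical
singularities \cite{Kaw99}. So, after shrinking $V$, the total space $\mc G_V$
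is canonical. Shrinking again, it has a resolution $W$ which is smooth over $V$
and fibrewise birational to it.

Some closed fibre of $W\to V$ has a good minimal model. By
\cite[Theorem~1.2]{HMX}, this implies that $W$ has a good minimal model over
$V$. Also, $K_{\mc G_V}$ is nef on a closed fibre, hence on the geometric
generic fibre. The latter is canonical, so it is crepant birational to a good
minimal model. Its canonical divisor is therefore semi-ample.
\end{proof}

Finally we recall Grothendieck's connectedness theorem, in the case that we
need.

\begin{thm}[{\cite[XIII, Th\'eor\`eme~2.1]{SGA2}}]\label{t-connected}
Let $(R,\mathfrak m)$ be a Cohen--Macaulay local ring, and let
$f_1,\dots,f_c\in\mathfrak m$. If $\dim R\ge c+2$, then the punctured spectrum
of $R/(f_1,\dots,f_c)$ is connected.
\end{thm}

The cited result is applied to the completion of $R$, which is Cohen--Macaulay,
hence equidimensional and connected in codimension one.

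%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Toroidal geometry and universal minimal models}\label{s-universal}

\subsection{Lattice points}

Let $\mc I$ be a finite set, and let $A$ be a matrix with columns $A_i\in\N^q$
for $i\in\mc I$. For $I\subset\mc I$ we regard $\N^I$ as a subset of
$\N^{\mc I}$. The next lemma concerns integer programs with a fixed matrix and a
varying right-hand side. The use of short integral relations in Step~2 is
standard in that subject; compare \cite{Wol,CGST}.

\begin{lem}\label{l-lattice}
There exist a finite set $\Xi$ of integral linear forms on $\Z^q$, a finite set
$F\subset\N^q$, and vectors $\rho_1,\dots,\rho_\kappa\in\N^q$, depending only on
$A$, with the following property. Let $\beta_1,\dots,\beta_e\in\N^q$ be such
that no $\lambda\in\Xi$ takes both a positive and a negative value on them. Then
we can write
\[
\beta_l=b_l+\sum_kc_{lk}\rho_k,\qquad b_l\in F,\quad c_{lk}\in\N,
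\]
so that the following holds. Let $I\subset\mc I$ and $h\in\N^e$, and put
\[
h'_k=\sum_lh_lc_{lk},\qquad
\Pi=\Big\{n\in\N^I \;\Big|\; An=\sum_lh_l\beta_l\Big\}.
\]
If $\Pi$ is nonempty, then every integral linear form that is bounded below on
$\Pi$ attains its minimum on $\Pi$ at a point
\[
n_0+\sum_{k:\,h'_k>0}h'_k\nu_k,\qquad\text{where }\ n_0,\nu_k\in\N^I,\quad
An_0=\sum_lh_lb_l,\quad A\nu_k=\rho_k .
\]
\end{lem}

\begin{proof}
\emph{Step~1}. We first make the choices. Call $J\subset\mc I$
\emph{independent} if the $A_i$, $i\in J$, are linearly independent, and in that
case let $C_J$ be the cone they generate. Choose a rational simplicial fan
$\Sigma$ with support $\R_{\ge0}^q$ such that each $C_J$ is a union of cones of
$\Sigma$. Choose $\Xi$ so that each cone of $\Sigma$ is an intersection of
half-spaces $\{\lambda\ge0\}$ with $\lambda\in\Xi$. Choose integral generators
$\rho_1,\dots,\rho_\kappa$ of the rays of $\Sigma$, so divisible that
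$\rho_k\in C_J$ implies $\rho_k\in A(\N^J)$.

Let $\varphi_k\colon\R^q_{\ge0}\to\R_{\ge0}$ be the function that is linear on
each cone of $\Sigma$, equals $1$ at $\rho_k$, and vanishes on the other rays.
Then $x=\sum_k\varphi_k(x)\rho_k$ for all $x$, and each $\varphi_k$ is
Lipschitz. Choose a positive integer $\delta$ such that every dependent set $J$
supports a nonzero integral vector in $\ker A$ with entries of absolute value at
most $\delta$. Choose $L\in\N$ with
\[
|\varphi_k(x+An')-\varphi_k(x)|\le L
\quad\text{for all $k$, }\ x\in\R^q_{\ge0},\ n'\in[0,\delta]^{\mc I}.
\]
Let $F$ be the set of integral points of $\sum_k[0,L+1]\rho_k$, and put
\[
c_{lk}=\max\{0,\lfloor\varphi_k(\beta_l)\rfloor-L\},\qquad
b_l=\beta_l-\sum_kc_{lk}\rho_k\in F .
\]

By the sign condition, $\lambda(\sum_l\beta_l)\ge0$ implies
$\lambda(\beta_l)\ge0$ for all $l$, whenever $\lambda\in\Xi$. So a cone of
$\Sigma$ containing $\sum_l\beta_l$ contains every $\beta_l$. If $h'_k>0$, then
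some $l$ has $h_l\ge1$ and $c_{lk}>0$, and for this $l$ we have
$\varphi_k(\beta_l)\ge c_{lk}+L$. Hence
\begin{equation}\label{e-margin}
\varphi_k\Big(\sum_lh_l\beta_l\Big)=\sum_lh_l\varphi_k(\beta_l)\ge h'_k+L
\qquad\text{whenever }h'_k>0 .
\end{equation}

\medskip
\emph{Step~2}. Among the points of $\Pi$ minimising the given linear form, let
$n$ be the lexicographically smallest. We claim that $J=\{i\mid n_i\ge\delta\}$
is independent. Otherwise there is an integral vector $u\ne0$ with
$n\pm u\in\Pi$. Both points then minimise the form, and one of them is
lexicographically smaller than $n$, a contradiction.

Write $n=n'+n''$, where $n''$ is the part of $n$ supported on $J$. By
\eqref{e-margin} and the choice of $L$, we have $\varphi_k(An'')\ge h'_k$ for
all $k$. The smallest cone of $\Sigma$ containing $An''$ lies in $C_J$. So, for
each $k$ with $\varphi_k(An'')>0$, there is $\nu_k\in\N^J$ with $A\nu_k=\rho_k$.
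Since $A$ is injective on $\R^J$, we get
\[
n''=\sum\varphi_k(An'')\nu_k\ge\sum h'_k\nu_k
\]
coordinatewise, the sums being over these $k$. Take $n_0=n-\sum h'_k\nu_k$.
\end{proof}

\subsection{Toroidalisation of the universal family}\label{ss-toroidal}

For the rest of this section, fix a positive integer $e_0$ and an admissible
family $\mc G\to T$, where $T$ is integral with function field of characteristic
zero. Until \S\ref{ss-spread} we work over $\Q$. Choose a smooth dense affine
open subset $U\subset T_\Q$ such that $\mc G_U$ is a variety with canonical
singularities and $K_{\mc G_U}$ is semi-ample over $U$.

By \cite[Theorem~1.1]{ADK}, which extends \cite{AK}, a dominant morphism of
varieties over a field of characteristic zero becomes, after projective
birational modifications of source and target, a toroidal morphism of smooth
varieties with simple normal crossing boundaries. As in \cite{BQ}, we apply this
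to the universal family. More precisely, we apply it to the closure of $\mc G_U$
in $\PP\times\overline U$, where $\overline U$ is a projective compactification
of $U$. We obtain a toroidal morphism of smooth projective varieties
\[
\Phi\colon\Big(\mc V,\ \mc D=\sum_{i\in\mc I}\mc D_i\Big)\longrightarrow
\Big(\mc B,\ \mc E=\sum_{j=1}^q\mc E_j\Big)
\]
and a morphism $\mc V\to\PP$. Write $\Phi^*\mc E_j=\sum_iA_{ji}\mc D_i$, and
apply Lemma~\ref{l-lattice} to the matrix $A=(A_{ji})$ to get $\Xi$, $F$ and the
$\rho_k$.

Shrinking $U$, we may regard it as an open subset of $\mc B\setminus\mc E$. We
may also assume that $\Phi$ is smooth over $U$, and that its fibres over $U$ are
geometrically integral, are not contained in $\mc D$, and meet the locus where
$\mc V_U\to\mc G_U$ is an isomorphism.

Formally locally, $\Phi$ is a dominant monomial map. Hence
$\Phi^*\Omega_{\mc B}(\log\mc E)$ is a subbundle of $\Omega_{\mc V}(\log\mc D)$.
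Denote by $\omega^{\log}$ the determinant of the quotient. Near any point it has
a generator
\begin{equation}\label{e-eta}
\eta=\dlog g_1\wedge\dots\wedge\dlog g_d,
\end{equation}
where each $g_k$ is either a unit or a local equation of a component of $\mc D$.

\subsection{Auxiliary bases}\label{ss-aux}

Cover $\mc B$ by finitely many affine open sets $B$ on which each $\mc E_j$ has
an equation $x_j$ and $\omega_{\mc B}(\mc E)$ has a generator $\theta_B$.
Consider the finitely many tuples
\[
\mathbf b=(b_1,\dots,b_r)=(b_1,\dots,b_e,\rho_1,\dots,\rho_\kappa),
\qquad 0\le e\le e_0,\quad b_1,\dots,b_e\in F .
\]
For each pair $(B,\mathbf b)$ define
\[
S=S(B,\mathbf b)=\Big\{(z,u,y)\in B\times\Gm^q\times\Aff^r\;\Big|\;
u_jx_j(z)=\prod_{l=1}^ry_l^{b_{lj}}\ \text{ for all }j\Big\}.
\]
The map $B\times\Gm^q\to\Aff^q$ given by the functions $u_jx_j$ is smooth,
because $\mc E$ has simple normal crossings. Its relative canonical sheaf is
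generated by $\theta_B$, because
\[
\theta_B\wedge\bigwedge_jd(u_jx_j)=x_1\cdots x_q\,\theta_B\wedge\bigwedge_jdu_j
\]
has no zeros or poles. The projection $S\to\Aff^r$ is a base change of this map.
So $S$ is smooth and affine, and $\omega_S$ is generated by
\[
\theta=\theta_B\wedge dy_1\wedge\dots\wedge dy_r .
\]
The open set $y_1\cdots y_r\ne0$ is dense and is isomorphic to
$(B\setminus\mc E)\times\Gm^r$, so $S$ is integral.

Put $S^\circ=(U\cap B)\times\Gm^r$, and apply Lemma~\ref{l-exist} to
$\mc G_U\times_US^\circ$. We obtain a good model $(\mc X,\mc L,\mc M)$ over $S$,
with function field $\Q(\mc V)(y_1,\dots,y_r)$. As there are finitely many pairs
$(B,\mathbf b)$, we can choose one type $(m,a)$ for all of them. We call these
the \emph{universal minimal models}.

\begin{lem}\label{l-expansion}
Let $a'\in\{0,a\}$. Every $(m,a')$-form regular over $S$ is a finite sum of
regular forms
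\begin{equation}\label{e-eigen}
s=\sigma\,y^\alpha\,(y_1\cdots y_r)^{-m},
\end{equation}
where $\alpha\in\Z^r$ and $\sigma$ is an $(m,a')$-form on the generic fibre of
$\Phi$.

For each regular form \eqref{e-eigen}, the set $\Phi^{-1}(B)$ is covered by
finitely many open sets on each of which the following holds. The components of
$\mc D$ meeting the open set have equations $z_i$, $i\in I$; the sheaf
$\omega^{\log}$ has a generator $\eta$ as in \eqref{e-eta}; a homogeneous
coordinate $w$ generates $\mc O(1)$; and there is a finite expansion
\begin{equation}\label{e-expansion}
\sigma=\Big(\sum_{\mu}f_\mu z^\mu\Big)\eta^mw^{a'},\qquad \mu\in\Z^I,
\end{equation}
with regular functions $f_\mu$, in which every $\mu$ satisfies
\begin{equation}\label{e-ineq}
\langle\mu,n\rangle+\langle\alpha,h\rangle\ge m
\quad\text{for all }\ 0\ne(n,h)\in\N^I\times\N^r\ \text{ with }\
An=\sum_{l=1}^rh_lb_l .
\end{equation}
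\end{lem}

\begin{proof}
The group $(\Q^*)^r$ acts on $S$ over $B$, by scaling the $y_l$ and adjusting
the $u_j$. It acts compatibly on $\Q(\mc V)(y_1,\dots,y_r)$, so it preserves the
space of regular forms. A regular form has no poles on
$\Phi^{-1}(U\cap B)\times\Gm^r$, so it is a Laurent polynomial in $y$. By
independence of characters, each of its terms is regular. This proves the first
assertion.

Let $s\neq0$ be a regular form as in \eqref{e-eigen}, and let $p\in\Phi^{-1}(B)$
be a closed point. Let $I$ index the components of $\mc D$ through $p$. Choose
$z_i,\eta,w$ near $p$, and write $\sigma=f\eta^mw^{a'}$. Since
$(\Phi^{-1}(B)\setminus\mc D)\times\Gm^r$ is a model over $S$, the poles of $f$
near $p$ lie in $\mc D$.

Complete the $z_i$ to a regular system of parameters at $p$. Expand $f$ as a
Laurent series in the $z_i$, whose coefficients are power series in the other
parameters, and let $M\subset\Z^I$ be the set of exponents that occur. It is
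bounded below, so it has finitely many minimal elements. By faithful flatness of
completion, $f=\sum f_\mu z^\mu$ with $f_\mu\in\mc O_{\mc V,p}$, where $\mu$
runs over these minimal elements.

Let $(n,h)$ be as in \eqref{e-ineq}. Let $\mathrm v$ be the monomial valuation
on $\mc V\times\Aff^r$ near $(p,0)$ with $\mathrm v(z_i)=n_i$ and
$\mathrm v(y_l)=h_l$. It is a positive integral multiple of $\ord_E$, where $E$
is an lc place of the simple normal crossing divisor $\prod z_i\prod y_l=0$. We
have
\[
\mathrm v(fy^\alpha)=\min_{\mu\in M}\langle\mu,n\rangle+\langle\alpha,h\rangle .
\]
The equation $An=\sum h_lb_l$ says that $\mathrm v(u_j)=0$ for all $j$. So
$\mathrm v$ has a centre on $S$, and $E$ lies on a model over $S$. Now
\[
s\,\theta^m=\pm fy^\alpha\,
(\eta\wedge\theta_B\wedge\dlog y_1\wedge\dots\wedge\dlog y_r)^m\,w^{a'},
\]
and the form in parentheses has a simple pole along $E$. Since $\theta$
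generates $\omega_S$, regularity of $s$ gives $\ord_E(fy^\alpha)\ge m$. Hence
$\mathrm v(fy^\alpha)\ge m$, which is \eqref{e-ineq}. The expansion holds on a
neighbourhood of $p$, and finitely many such neighbourhoods cover
$\Phi^{-1}(B)$.
\end{proof}

For each universal minimal model, we fix finitely many forms \eqref{e-eigen}
generating $\mc L$ and finitely many generating $\mc M$. We call them the
\emph{distinguished sections}.

\subsection{Spreading out}\label{ss-spread}

So far we have chosen finitely many varieties, morphisms, sheaves, sections,
open covers and identities over $\Q$. By \cite[\S\S8--9]{EGA}, they extend over
$\Lambda=\Z[1/N]$ for some $N$. We keep the same notation, and choose $N$ so
that the following hold.
\begin{itemize}
\item[(S1)] The schemes $\mc V$ and $\mc B$ are projective over $\Lambda$, and
$\Phi^*\mc E_j=\sum A_{ji}\mc D_i$ as Cartier divisors. The scheme $U$ is open
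in both $T$ and $\mc B\setminus\mc E$, and the fibres over $U$ have the
properties listed in \S\ref{ss-toroidal}. The sets $B$ cover $\mc B$.
\item[(S2)] Each $S$ is given by the equations of \S\ref{ss-aux} and is smooth
over $\Lambda$, and $\theta$ generates $\omega_{S/\Lambda}$.
\item[(S3)] Each $\mc X$ is flat over $\Lambda$, with equidimensional,
Cohen--Macaulay and geometrically normal fibres. The morphism $\mc X\to S$ is
projective and surjective with geometrically connected fibres, and restricts to
$\mc G_U\times_US^\circ$ over $S^\circ$.
\item[(S4)] There is an open subset $\mc X^\flat\subset\mc X$, smooth over
$\Lambda$, whose complement has codimension at least two in each fibre over
$\Lambda$. It contains the smooth locus of $\mc G_U\times_US^\circ\to S^\circ$.
The map to $\PP$ is defined on $\mc X^\flat$, and there
$\mc L=\omega_{\mc X/S}^{\otimes m}$ and
$\mc M=\omega_{\mc X/S}^{\otimes m}\otimes\mc O(a)$, where
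$\omega_{\mc X/S}=\omega_{\mc X/\Lambda}\otimes\omega_{S/\Lambda}^{-1}$.
\item[(S5)] The sheaves $\mc L,\mc M$ are invertible and generated by the
distinguished sections, and $\mc M$ is very ample over $S$. For each
distinguished section, the open sets of Lemma~\ref{l-expansion} cover
$\Phi^{-1}(B)$, and $z_i,g_k,f_\mu,w$ retain their stated properties. The
identities \eqref{e-eigen} and \eqref{e-expansion} hold at the generic point of
every fibre over $S^\circ$ that meets the open set in question.
\end{itemize}

\begin{prop}\label{p-regular}
Let $Z$ be a base over $\Lambda$, and $\gamma_0\colon Z\to B$ a morphism sending
the generic point into $U$. Let $G$ be the induced fibre of $\mc G$ over the
function field $K$ of $Z$. Assume that
\[
\gamma_0^*x_j=(\text{unit})\cdot\prod_{l=1}^e\pi_l^{\beta_{lj}}
\qquad\text{for all }j,
\]
where $e\le e_0$, the functions $\pi_l$ are as in Lemma~\ref{l-logforms}, and
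the vectors $\beta_l\in\N^q$ satisfy the sign condition of
Lemma~\ref{l-lattice}. Then $\gamma_0$ lifts to a morphism
$\gamma\colon Z\to S(B,\mathbf b)$, for some $\mathbf b$, such that the generic
point maps into $S^\circ$ and every distinguished section restricts to a form on
$G$ that is regular over $Z$.
\end{prop}

\begin{proof}
Write $\beta_l=b_l+\sum_kc_{lk}\rho_k$ as in Lemma~\ref{l-lattice}, and let
$\mathbf b=(b_1,\dots,b_e,\rho_1,\dots,\rho_\kappa)$. Define $\gamma$ by
\[
y_l=\pi_l\quad(1\le l\le e),\qquad
y_{e+k}=\prod_l\pi_l^{c_{lk}}\quad(1\le k\le\kappa).
\]
The equations of $S$ then determine the $u_j$, and these are units on $Z$.

Let $s$ be a distinguished section, and $E$ a divisor of $G/Z$. As $\mc V$ is
proper over $\Lambda$, the morphism $\Spec K(G)\to\mc V$ extends to the
valuation ring of $E$. The image lies in $\Phi^{-1}(B)$, hence in one of the
open sets of Lemma~\ref{l-expansion}. Put
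\[
n_i=\ord_Ez_i,\qquad h_l=\ord_E\pi_l,\qquad
h'_k=\ord_Ey_{e+k}=\sum_lh_lc_{lk}.
\]
Computing $\ord_Ex_j$ in two ways gives
\[
An=\sum_lh_l\beta_l=\sum_lh_lb_l+\sum_kh'_k\rho_k .
\]
Write $|\cdot|$ for the sum of the entries of a vector. By \eqref{e-eigen} and
\eqref{e-expansion},
\begin{equation}\label{e-order}
\ord_E(s|_G)\ge
\min_\mu\big(\langle\mu,n\rangle+\langle\alpha,(h,h')\rangle\big)
-m(|h|+|h'|)+m\ord_E\eta .
\end{equation}

Assume first that $h\ne0$. Fix $\mu$, and let $\Pi\ni n$ be as in
Lemma~\ref{l-lattice}. By \eqref{e-ineq}, the form $\langle\mu,\cdot\rangle$ is
bounded below on $\Pi$. So it attains its minimum at a point
$n^*=n_0+\sum h'_k\nu_k$ as in that lemma. Denoting the standard basis of
$\Z^\kappa$ by $\mathbf e_k$, we have
\[
\big(n^*,(h,h')\big)=\big(n_0,(h,0)\big)
+\sum_{k:\,h'_k>0}h'_k\big(\nu_k,(0,\mathbf e_k)\big).
\]
This is a sum of $1+|h'|$ nonzero vectors, and \eqref{e-ineq} applies to each of
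them. Hence the minimum in \eqref{e-order} is at least $m(1+|h'|)$. By
Lemma~\ref{l-logforms}, $\ord_E\eta\ge|h|-1$. Therefore $\ord_E(s|_G)\ge0$.

Now assume that $h=0$, so that $h'=0$. If $n\ne0$, then the minimum in
\eqref{e-order} is at least $m$, and $\ord_E\eta\ge-1$. If $n=0$, then the
minimum is $0$. In this case the $g_k$ are units along $E$, so $\ord_E\eta\ge0$.
In both cases $\ord_E(s|_G)\ge0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Bounding singular fibres}

\subsection{Restriction of universal minimal models}

The morphism $\mc X\to S$ need not be flat. So a pullback of it could a priori
be non-normal, or have extra components of large dimension. We show that
regularity of the restricted forms excludes this.

\begin{prop}\label{p-restrict}
Let $\mc X\to S$ be a universal minimal model as in \S\ref{ss-spread}. Let $Z$
be a base over $\Lambda$, and $\gamma\colon Z\to S$ a morphism sending the
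generic point into $S^\circ$. Let $G$ be the generic fibre of
$X=\mc X\times_SZ$. Assume that every distinguished section restricts to a form
on $G$ that is regular over $Z$. Then $(X,\mc L|_X,\mc M|_X)$ is a good model of
$G$ of type $(m,a)$.
\end{prop}

\begin{proof}
\emph{Step~1}. In this step we set up an adjunction map. Let $c$ be the relative
dimension of $S$ over $\Lambda$. The statement is local on $Z$. So we may assume
that the graph of $\gamma$ is cut out by functions $f_1,\dots,f_c$ on an open
subset of $S\times_\Lambda Z$. Along the graph, $df_1\wedge\dots\wedge df_c$ is
a unit multiple of $\theta$.

Let $P$ be the inverse image of this open subset in $\mc X\times_\Lambda Z$, and
let $P^\flat\subset P$ be the inverse image of $\mc X^\flat$. By (S3) and (S4),
$P$ is normal and Cohen--Macaulay, and $P\setminus P^\flat$ has codimension at
least two. The scheme $X$ is defined in $P$ by $f_1,\dots,f_c$.

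Let $X'\subset X$ be the closure of $G$ with its reduced structure. It has
codimension $c$ in $P$, and its generic point lies in $P^\flat$. Let $Y$ be its
normalisation, and $\iota\colon Y\to P$ the induced finite morphism. Duality for
$\iota$ (see \cite{Har}) gives
\[
\iota_*\omega_{Y/Z}=\mc Ext^c_P(\iota_*\mc O_Y,\omega_{P/Z}).
\]
The Koszul complex of $f_1,\dots,f_c$ maps to $\iota_*\mc O_Y$, whether or not
it is exact. Apply $R\mc Hom(-,\omega_{P/Z})$ to this map and take cohomology in
degree $c$. We obtain an $\mc O_P$-linear map
\[
\tau\colon\iota_*\omega_{Y/Z}\longrightarrow\omega_{P/Z}\otimes\mc O_X .
\]
At the generic point of $G$, both $P$ and $X$ are smooth over $Z$, and $\tau$ is
the adjunction isomorphism
$\phi\mapsto\pm\phi\wedge df_1\wedge\dots\wedge df_c$.

\medskip
\emph{Step~2}. In this step we compute orders along the prime divisors of $Y$.
Let $\xi\in Y$ be a point of codimension one, and put $p=\iota(\xi)$. Choose
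$\phi\in(\iota_*\omega_{Y/Z})_p$ generating $\omega_{Y/Z}$ at $\xi$, and lift
$\tau(\phi)$ to $\psi\in(\omega_{P/Z})_p$. Then the relative form $\psi/\theta$
restricts on $G$ to $\phi$, up to a unit on $Z$.

Let $s$ be a distinguished section generating $\mc L$ at $p$. By (S4),
$(\psi/\theta)^m$ is a section of $\mc L$ on $P^\flat$ near $p$. Since $P$ is
normal,
\[
(\psi/\theta)^m=gs\qquad\text{for some }g\in\mc O_{P,p}.
\]
Restricting to $G$ and taking orders at $\xi$, we get
\[
0=\ord_\xi(g|_Y)+\ord_\xi(s|_G).
\]
Both terms are non-negative, the second by hypothesis. So $\ord_\xi(s|_G)=0$,
and $g$ is a unit at $p$.

Similarly, let $s'$ be a distinguished section generating $\mc M$ at $p$, and
let $w$ be a homogeneous coordinate of minimal order at $\xi$. Then
$(\psi/\theta)^mw^a=g's'$ with $g'\in\mc O_{P,p}$, and the same argument gives
$\ord_\xi(s'|_G)=0$.

\medskip
\emph{Step~3}. In this step we show that $X=X'=Y$ near $p$. Since $g$ is a unit,
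$\psi$ generates $\omega_{P/Z}$ in codimension one near $p$. As $\omega_{P/Z}$
is reflexive, it is free at $p$ with basis $\psi$. So the target of $\tau_p$ is
a free $\mc O_{X,p}$-module with basis $\tau(\phi)$, and $\tau_p$ is surjective.

The source of $\tau_p$ is annihilated by the ideal of $X'$. Hence
$\mc O_{X,p}=\mc O_{X',p}$. The source is also torsion-free of rank one over
this ring, so $\tau_p$ is an isomorphism. Therefore
\[
(\iota_*\omega_{Y/Z})_p=\mc O_{X',p}\cdot\phi .
\]
The left-hand side is stable under multiplication by $(\iota_*\mc O_Y)_p$. It
follows that $(\iota_*\mc O_Y)_p=\mc O_{X',p}$, as claimed.

Every point of codimension one of $X'$ is the image of a point of codimension
one of $Y$. So at all points of codimension at most one of $X'$, the scheme $X$
coincides with $X'$ and is regular.

\medskip
\emph{Step~4}. In this step we exclude other components and conclude. By (S3),
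$X$ is connected. Suppose that it is reducible, and let $X''$ be the union of
the components other than $X'$. Let $p$ be a generic point of $X'\cap X''$. By
Step~3, $\dim\mc O_{X',p}\ge2$, so $\dim\mc O_{P,p}\ge c+2$. The punctured
spectrum of $\mc O_{X,p}$ is the disjoint union of the nonempty closed subsets
given by $X'$ and $X''$. This contradicts Theorem~\ref{t-connected}.

Thus $X$ is irreducible of codimension $c$ in the Cohen--Macaulay scheme $P$. So
$f_1,\dots,f_c$ is a regular sequence along $X$, and $X$ is Cohen--Macaulay. By
Step~3 it is regular in codimension one, hence normal. Condition (a) of
\S\ref{ss-good} follows from (S5). Condition (b) follows from the hypothesis and
Step~2.
\end{proof}

\subsection{Proofs of the main results}

All the theorems of the introduction follow from the next statement.

\begin{thm}\label{t-universal}
Let $\mc G\to T$ be an admissible family, and $e_0$ a positive integer. There
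exist a positive integer $N$, finitely many types $(m_i,a_i)$, and finitely many
projective morphisms $\mc X_i\to S_i$ of schemes of finite type over $\Z$, with
the following property. Let $Z$ be either
\begin{itemize}
\item[\emph{(i)}] an excellent integral Dedekind scheme over $\Z[1/N]$, or
\item[\emph{(ii)}] a variety of dimension at most $e_0$ over $\Bbbk$.
\end{itemize}
Let $K$ be its function field, and $G$ the fibre of $\mc G$ over a $K$-point of
$T$. Then, after replacing $Z$ by a resolution in case \emph{(ii)}, $G$ has a
good model $X$ over $Z$ of one of the types $(m_i,a_i)$. Zariski locally on $Z$,
the morphism $X\to Z$ is a base change of one of the $\mc X_i\to S_i$.
\end{thm}

\begin{proof}
\emph{Step~1}. We use Noetherian induction on $T$. It is enough to treat the
$K$-points of some nonempty open subset of $T$, assuming that $T$ is integral.
If its function field has characteristic $p>0$, we make $N$ divisible by $p$,
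and then there are no such points. Otherwise we apply the constructions of
Section~\ref{s-universal}. They give an integer $N$, a nonempty open subset
$U\subset T$, a type $(m,a)$, and finitely many universal minimal models. So
assume that the $K$-point lies in $U$.

\medskip
\emph{Step~2}. We arrange the hypotheses of Proposition~\ref{p-regular} locally
on $Z$. In case (i), the $K$-point extends to a morphism
$\gamma_0\colon Z\to\mc B$ because $\mc B$ is proper. Near a closed point of
$Z$, take $e=1$ and let $\pi_1$ be a uniformiser. The sign condition is then
empty.

In case (ii), write each $\lambda\in\Xi$ as $\lambda^+-\lambda^-$ with
$\lambda^\pm\in\N^q$, and consider the ideal
\[
\mathfrak a_\lambda=\mc O_{\mc B}\Big(-\sum_j\lambda^+_j\mc E_j\Big)
+\mc O_{\mc B}\Big(-\sum_j\lambda^-_j\mc E_j\Big).
\]
Replace $Z$ by a resolution on which the $K$-point extends to
$\gamma_0\colon Z\to\mc B$, every $\mathfrak a_\lambda\mc O_Z$ is invertible,
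and $\gamma_0^{-1}(\mc E)$ has simple normal crossing support. Fix a point
$z\in Z$. Let $\pi_1,\dots,\pi_e$ be equations of the components of
$\gamma_0^{-1}(\mc E)$ through $z$, so that $e\le e_0$. Let $\beta_{lj}$ be the
multiplicity of $\gamma_0^*\mc E_j$ along $\pi_l=0$. As
$\mathfrak a_\lambda\mc O_{Z,z}$ is principal, one of its two monomial
generators divides the other. So the numbers $\lambda(\beta_l)$ are all
non-negative or all non-positive, which is the sign condition.

\medskip
\emph{Step~3}. By Propositions~\ref{p-regular} and~\ref{p-restrict}, each point
of $Z$ has a neighbourhood over which $G$ has a good model of type $(m,a)$, and
this model is a base change of a universal minimal model. By
Lemma~\ref{l-unique}, these models glue.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-higher}]
Apply Theorem~\ref{t-universal}(ii), with $e_0=e$, to the family of
Lemma~\ref{l-admissible}. Let $m$ be a common multiple of the $m_i$, and let
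$\mc P$ be the set of fibres of the morphisms $\mc X_i\to S_i$ over
$\Bbbk$-points. Then (3) is clear. Since $Z'$ is smooth, (1) and (2) follow from
\S\ref{ss-good}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t-curves} and~\ref{t-arith}]
On a Calabi--Yau variety in characteristic zero, some multiple of an ample
Cartier divisor, depending only on the dimension, is very ample
\cite[Theorem~1.1, Lemma~1.2]{Kol}. So, after enlarging $v$, we may assume in
all cases that $H$ is very ample.

Apply Theorem~\ref{t-universal}(i), with $e_0=1$, to the family of
Lemma~\ref{l-admissible}. We obtain a good model $f\colon X\to Z$ of some type
$(m_i,a_i)$. It is normal and Cohen--Macaulay with canonical singularities, and
it is flat because $Z$ is Dedekind.

The sheaf $\mc L|_G$ is globally generated and numerically trivial, hence
trivial. So $f_*\mc L$ is torsion-free of rank one, hence invertible. The
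surjection $f^*f_*\mc L\to\mc L$ is then an isomorphism, that is,
$m_iK_{X/Z}\sim0/Z$. Moreover, $\mc M$ is very ample over $Z$ and
$\mc M|_G\cong\mc O_G(a_iH)$. We take for $m$ and $a$ common multiples of the
$m_i$ and of the $a_i$ respectively. This proves Theorem~\ref{t-arith}, and also
parts (1) and (2) of Theorem~\ref{t-curves}, since $N$ is invertible in $\Bbbk$.
Part (3) holds because every closed fibre of $f$ is a fibre of some
$\mc X_i\to S_i$ over a $\Bbbk$-point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-types}]
The number of irreducible components is bounded in any bounded family. Over
$\C$, a projective morphism is topologically locally trivial over each stratum
of a finite stratification of its base \cite{Ver}, so only finitely many
homeomorphism types occur.

Both $X$ and $Y$ have canonical singularities, and their canonical divisors are
nef over $Z$. By the negativity lemma, $K_X$ and $K_Y$ have the same pullback to
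a common resolution. So every prime divisor on $X$ has discrepancy zero with
respect to $Y$. As $Y$ is terminal, such a divisor is not exceptional over $Y$.
Hence $Y\dashrightarrow X$ is a crepant birational contraction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
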